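\documentclass[aps,pre,preprint]{revtex4-2}
\usepackage{amsmath,amssymb}
\begin{document}

\title{Exact sampling at critical points with fields by doubling two replicas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The two-replica graphical representation is used to turn two independent equilibrium configurations of an Ising ferromagnet in arbitrary fields into one equilibrium configuration of a system twice as large. For periodic planar systems with a fourfold axis, this step is proved to succeed with probability at least $1/3$ at every size, temperature and field. Iterating it gives exact, independent samples of $N$ spins in expected time $O(N^{2.59})$. The result covers the whole phase diagram of the Ising model in a staggered field and of hard squares. No spin-flip symmetry is needed. On a solvable critical line that lacks this symmetry, the effective dynamic exponent is shown to be $1.846\ldots$, below the lower bound of $2$ known for local dynamics of the Ising model.
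\end{abstract}

\maketitle

Cluster algorithms \cite{SwWa,Wolff} remove most of the critical slowing of the Ising model. They depend on the freedom to reverse a large cluster at no cost, and a field takes this freedom away. Redner, Machta and Chayes (RMC) restored it by simulating two replicas in the same field \cite{RMC,CMR}. Their clusters live on the sites where the replicas disagree, feel no net field, and percolate exactly when the spin system orders. For the square lattice in a staggered field they measured a dynamic exponent $z<0.5$.

Two difficulties remain. First, the speed of the RMC algorithm is known only from simulation. Second, it rests on a special property of the staggered field, namely that an odd translation followed by a global spin flip is a symmetry. Li and Machta \cite{LiMa} measured $z<0.4$ with this move and an exponent near $2$ without it. They left open the problem of efficiently simulating critical systems with fields when no such move exists.

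The rigorous sampling methods now available do not settle these questions. Polynomial time algorithms exist for ferromagnets with fields of one sign \cite{JeSi}, and exact ones for planar systems in zero field \cite{Ullrich,ThMi}. With fields of both signs on a general graph, the problem is as hard as approximately counting independent sets in bipartite graphs \cite{GoJe}. Local dynamics in any field can be controlled by the zero-field susceptibility \cite{DSS,BaDa}, but this is useful only at or above the zero-field critical temperature. For hard squares, which are a limit of the staggered field model, there are algorithms for activity below $2.538$ \cite{SSSY} and for large activity \cite{HPR}. The recent algorithm for general planar graphs \cite{GuZh} needs small activity. We know of no published polynomial bound, for exact or approximate sampling, along the critical line in a nonzero staggered field.

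Here we give an algorithm that produces exact samples in polynomial expected time, with one bound for all temperatures and fields. It applies to every periodic planar ferromagnet with a fourfold axis, whether or not the spins can be reversed by a symmetry. We also express its running time, up to a logarithmic factor, in terms of equilibrium free energies. This allows the exponent to be computed at solvable critical points.

The method is not a Markov chain. Two replicas of a torus may be regarded as two disconnected sheets lying over it. A torus of twice the area also consists of two sheets, joined so that certain closed paths lead from one sheet to the other. The two systems differ only in the boundary condition on the difference between the sheets. If no two-replica cluster contains such a path, the boundary condition can be changed at no cost by exchanging some spins between the replicas. The result is an equilibrium configuration of the larger torus. Repeating the step builds a large system out of unit cells.

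Several ingredients have precedents. The graphical representation is that of Refs.~\cite{RMC,CMR}. Hasenbusch \cite{Has} used zero-field clusters to switch between periodic and antiperiodic boundary conditions. Ruozzi \cite{Ruozzi} proved that the partition function of a double cover of a ferromagnet is at most the square of the original one; see also Ref.~\cite{Vontobel}. Georgii and Higuchi \cite{GeHi} used the impossibility of crossing plus and minus paths to limit the number of phases in a staggered field. Recursive merging of independent subsystems, with importance weights, appears in Ref.~\cite{Lindsten}. What we add is the exact lifting step, a uniform lower bound on its success probability, and the resulting sampler.

We proceed as follows. After stating the result, we extend the two-replica joint distribution to double covers. We then bound the probability that the clusters obstruct the lift. Next we give the algorithm, prove that it is valid and find its running time. We end with the exponent at criticality and some extensions.

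On a finite graph $G$ the Hamiltonian is
\begin{equation}
{\cal H}[\sigma]=-\sum_{\langle i,j\rangle}J_{ij}\sigma_i\sigma_j-\sum_i H_i\sigma_i ,
\end{equation}
with $\sigma_i=\pm1$, $J_{ij}\geq0$ and arbitrary real $H_i$. Multiple bonds and loops are allowed, since they occur on small tori. The partition function at inverse temperature $\beta$ is $Z(G)$.

Call an infinite system {\em square-symmetric} if it has the following properties. Its graph is drawn in the plane without crossings. The graph, couplings and fields are invariant under the translations $\Lambda_0=L_0\mathbb{Z}^2$ and under a $90^\circ$ rotation about some point. The unit cell contains $N_0$ sites and finitely many bonds. The square lattice in a staggered field, $J_{ij}=1$ and $H_i=\pm H$ on the two sublattices, is an example with $L_0=2$.

Let $R$ be the $90^\circ$ rotation of vectors, and put
\begin{equation}
\ell_0=(L_0,0),\qquad \ell_{k+1}=\ell_k+R\ell_k .
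\end{equation}
Let $\Lambda_k$ be the lattice spanned by $\ell_k$ and $R\ell_k$, and let $G_k$ be the torus obtained by identifying points that differ by a vector of $\Lambda_k$. Then $G_k$ has $N_k=2^kN_0$ sites, and $G_{k+1}$ is a double cover of $G_k$. For $k=2m$ this is the ordinary $L\times L$ torus with $L=2^mL_0$. For odd $k$ it is a square torus tilted by $45^\circ$. Define
\begin{equation}
f=\lim_{k\to\infty}\frac{\ln Z(G_k)}{N_k},\qquad y_k=Z(G_k)\,e^{-fN_k}.
\label{eq:y}
\end{equation}
In counting operations we charge one unit for an arithmetic operation or a uniform random number.

\medskip
\noindent{\bf Theorem.} {\em For every square-symmetric system, every $\beta\geq 0$ and every $n\geq1$, the algorithm given below returns a configuration with exactly the Gibbs distribution on $G_n$. With $N=N_n$, it uses $O(N)$ memory, and its expected number of operations $T_n$ satisfies
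\begin{equation}
T_n\leq c'\,N^{\log_2 6}.
\label{eq:main}
\end{equation}
Moreover $1\leq y_k\leq3$ for all $k$, and
\begin{equation}
c\,N\prod_{k<n}y_k\;\leq\;T_n\;\leq\;c'\,n\,N\prod_{k<n}y_k .
\label{eq:cost}
\end{equation}
The positive constants $c$ and $c'$ depend only on the numbers of sites and bonds in the unit cell.}
\medskip

We begin with the joint distribution, for which $G$ and the fields may be arbitrary. A double cover $G_s$ of $G$ is specified by a sign $s_{ij}=\pm1$ on each bond. Its sites are the pairs $(i,\alpha)$ with $\alpha=\pm1$. Each bond $\langle i,j\rangle$ of $G$ gives two bonds, joining $(i,\alpha)$ to $(j,s_{ij}\alpha)$ for the two values of $\alpha$. Couplings and fields are inherited from $G$. The choice $s\equiv+1$, denoted by a subscript $+$, describes two independent replicas.

Write $\sigma_i$ and $\tau_i$ for the spins at $(i,+1)$ and $(i,-1)$, and set
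\begin{equation}
u_i=(\sigma_i+\tau_i)/2,\qquad v_i=(\sigma_i-\tau_i)/2 .
\end{equation}
A site is {\em active} if $u_i=0$, in which case $v_i=\pm1$; elsewhere $v_i=0$. A bond is active if both of its ends are. Since
\[
\sigma_i\sigma_j+\tau_i\tau_j=2u_iu_j+2v_iv_j,\qquad
\sigma_i\tau_j+\tau_i\sigma_j=2u_iu_j-2v_iv_j ,
\]
the Boltzmann weight on $G_s$ is
\begin{equation}
W_s(u,v)=\exp\Big[2\beta\sum_iH_iu_i+2\beta\sum_{\langle i,j\rangle}J_{ij}\,(u_iu_j+s_{ij}v_iv_j)\Big].
\end{equation}
Thus the fields act only on $u$, and the signs act only on $v$.

For an active bond,
\[
e^{2\beta J_{ij}s_{ij}v_iv_j}=e^{2\beta J_{ij}}\big[\,1-p_{ij}+p_{ij}\,\delta(v_iv_j,s_{ij})\big],
\qquad p_{ij}=1-e^{-4\beta J_{ij}} .
\]
Following Edwards and Sokal \cite{EdSo}, introduce occupation variables $\eta_{ij}\in\{0,1\}$ on the active bonds, with all other bonds vacant. Then $W_s=\sum_\eta X_s$, where
\begin{equation}
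X_s(u,v,\eta)=Y(u,\eta)\,\Delta_s(v,\eta).
\label{eq:X}
\end{equation}
The factor $\Delta_s$ is $1$ if $v_iv_j=s_{ij}$ on every occupied bond and is $0$ otherwise. The other factor,
\[
Y(u,\eta)=e^{2\beta\sum_iH_iu_i+2\beta\sum_{\langle i,j\rangle}J_{ij}u_iu_j}
\prod_{\langle i,j\rangle\ {\rm active}}e^{2\beta J_{ij}}\,p_{ij}^{\eta_{ij}}(1-p_{ij})^{1-\eta_{ij}},
\]
depends on neither $s$ nor $v$. A {\em cluster} is a maximal set of active sites connected by occupied bonds; it may be a single site. The weight $X_+$ is the RMC representation with its bonds restricted to active sites.

Call a closed path {\em odd} if the product of the $s_{ij}$ along it is $-1$. Call $\eta$ {\em frustrated} if some closed path of occupied bonds is odd. If $\eta$ is frustrated, then $\Delta_s(v,\eta)=0$ for all $v$. If it is not, there are unique signs $g_i$ on the active sites such that $g_ig_j=s_{ij}$ on every occupied bond and $g_i=+1$ at the first site of each cluster, in some fixed ordering. These signs depend only on $(u,\eta)$. With $(gv)_i=g_iv_i$,
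\begin{equation}
X_s(u,gv,\eta)=X_+(u,v,\eta).
\label{eq:gauge}
\end{equation}

Now draw $(u,v,\eta)$ with probability $X_+/Z(G)^2$. Reject it if $\eta$ is frustrated, and otherwise return $(u,gv)$. For fixed $(u,\eta)$ the map $v\mapsto gv$ is its own inverse. By Eq.~(\ref{eq:gauge}), and because frustrated $\eta$ contribute nothing to $W_s$,
\begin{equation}
{\rm Prob}\big[\text{accept and return }(u,v')\big]
=\sum_\eta\frac{X_s(u,v',\eta)}{Z(G)^2}=\frac{W_s(u,v')}{Z(G)^2}.
\label{eq:lift}
\end{equation}
Conditioned on acceptance, the output therefore has exactly the Gibbs distribution on $G_s$. The acceptance probability is
\begin{equation}
a={\rm Prob}[\eta\text{ is not frustrated}]=\frac{Z(G_s)}{Z(G)^2}.
\label{eq:a}
\end{equation}
In particular $a\leq1$, which is Ruozzi's inequality for double covers.

We next show that $a$ cannot be small when $G=G_k$ and $G_s=G_{k+1}$. To define $s$, designate either one of the two sites of $G_{k+1}$ over each site $i$ as $(i,+1)$. Denote the acceptance probability by $a_k$. The claim is that
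\begin{equation}
a_k\geq 1/3 .
\label{eq:third}
\end{equation}

A closed path on $G_k$, when unwound in the plane, has a displacement in $\Lambda_k$. Its {\em class} is this displacement modulo $2\Lambda_k$. There are four classes,
\[
0,\qquad e_1=\ell_k,\qquad e_2=R\ell_k,\qquad e_3=e_1+e_2 ,
\]
and they form the group $\mathbb{Z}_2\times\mathbb{Z}_2$. A path is odd precisely when it fails to close on $G_{k+1}$, that is, when its displacement is not in $\Lambda_{k+1}$. The odd classes are therefore $e_1$ and $e_2$. Two closed curves on a torus whose classes are nonzero and different have an odd intersection number, and so they meet. Since the graph has no crossings, two such paths share a site.

For a single replica, let $\Gamma(\sigma)$ be the group generated by the classes of the closed paths on which $\sigma=+1$. We say that $\sigma$ has type $0$ if $\Gamma(\sigma)=\{0\}$, type $j$ if $\Gamma(\sigma)=\{0,e_j\}$ for $j=1,2,3$, and type $4$ if $\Gamma(\sigma)$ is the whole group. Let $q_0,\ldots,q_4$ be the Gibbs probabilities of the five types. The $90^\circ$ rotation maps $G_k$ to itself, preserves the Hamiltonian and interchanges $e_1$ and $e_2$. Hence
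\begin{equation}
q_1=q_2 .
\end{equation}
This is the only use of the rotation in the proof of the theorem.

Suppose that $\eta$ is frustrated, so that some occupied closed path has class $e_j$ with $j=1$ or $2$. The path lies in one cluster, on which $(\sigma_i,\tau_i)$ is constant. Take first the case $\sigma=+1$, $\tau=-1$. Then $e_j\in\Gamma(\sigma)$. Every closed path of plus spins of $\tau$ avoids the occupied path, so $\Gamma(\tau)\subseteq\{0,e_j\}$. The pair of types is thus $(4,0)$, $(4,j)$, $(j,0)$ or $(j,j)$. The case $\sigma=-1$, $\tau=+1$ gives the same pairs in reverse order.

It follows that frustration is impossible if either replica has type $3$, or if the types are $(0,0)$, $(4,4)$, $(1,2)$ or $(2,1)$. The replicas are independent, so these disjoint cases have total probability
\begin{equation}
1-(1-q_3)^2+q_0^2+q_4^2+2q_1q_2 .
\label{eq:safe}
\end{equation}

A further contribution comes from the pairs $(4,0)$ and $(0,4)$, which are not always frustrated. Fix $(u,\eta)$, with $C$ clusters. The allowed $v$ are equally likely and are labelled by $\epsilon\in\{\pm1\}^C$, one sign per cluster. Raising an entry of $\epsilon$ raises $\sigma$ and lowers $\tau$. Let $E_{bb'}$ be the set of $\epsilon$ for which $\sigma$ has type $b$ and $\tau$ has type $b'$. Reversing all entries exchanges the replicas, so $|E_{bb'}|=|E_{b'b}|$.

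Take $\epsilon\in E_{12}$ and $\epsilon'\in E_{21}$, and form the entrywise maximum $\epsilon\vee\epsilon'$. Its $\sigma$ is plus wherever either of the original $\sigma$'s is plus, so it has type $4$. Its $\tau$ is plus only where both of the original $\tau$'s are plus. Hence $\Gamma(\tau)\subseteq\{0,e_2\}\cap\{0,e_1\}$, and $\tau$ has type $0$. Thus $\epsilon\vee\epsilon'\in E_{40}$. In the same way the entrywise minimum $\epsilon\wedge\epsilon'$ is in $E_{04}$.

The four functions theorem \cite{AhDa} states, as a special case, that any two subsets of $\{\pm1\}^C$ obey $|A||B|\leq|A\vee B||A\wedge B|$. Here $A\vee B$ and $A\wedge B$ are the sets of maxima and minima of an element of $A$ and an element of $B$. Therefore $|E_{12}||E_{21}|\leq|E_{40}||E_{04}|$, which gives
\[
|E_{12}|\leq|E_{40}| .
\]
We have already seen that $E_{12}$ is empty when $\eta$ is frustrated. Averaging over the unfrustrated $(u,\eta)$ now yields
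\begin{equation}
{\rm Prob}[\eta\text{ not frustrated, types }(4,0)]\geq{\rm Prob}[\text{types }(1,2)]=q_1q_2 ,
\end{equation}
and the same holds for $(0,4)$. Add these two terms to Eq.~(\ref{eq:safe}), and put $x=1-q_3=q_0+q_4+2q_1$. By the Cauchy--Schwarz inequality,
\begin{equation}
a_k\geq1-x^2+q_0^2+q_4^2+(2q_1)^2\geq1-x^2+\frac{x^2}{3}\geq\frac13 .
\end{equation}
This proves Eq.~(\ref{eq:third}). The argument uses no information about the location or nature of any phase transition.

The algorithm is recursive. A configuration on $G_0$ is drawn by enumerating its $2^{N_0}$ states. A configuration on $G_{k+1}$ is drawn as follows.

\begin{itemize}
\item Step 1: Call the algorithm twice, independently, to obtain $\sigma$ and $\tau$ on $G_k$.
\item Step 2: Occupy each active bond with $\sigma_i=\sigma_j$ independently with probability $p_{ij}=1-e^{-4\beta J_{ij}}$.
\item Step 3: Search each cluster, starting with $g=+1$ at its first site and imposing $g_j=s_{ij}g_i$ across occupied bonds. If a contradiction appears, discard both replicas and go back to Step 1.
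\item Step 4: Exchange $\sigma_i$ and $\tau_i$ at every active site with $g_i=-1$. Return the configuration with $\sigma_i$ at $(i,+1)$ and $\tau_i$ at $(i,-1)$.
\end{itemize}

Validity follows by induction on $k$. If the recursive calls are exact, Steps 1 and 2 draw from $X_+/Z(G_k)^2$, because Step 2 is the conditional distribution of $\eta$ given the spins. Step 3 tests for frustration, and Step 4 replaces $v$ by $gv$. The trials are independent and each succeeds with probability $a_k\geq1/3$, so the loop ends with probability one. By Eq.~(\ref{eq:lift}) its output is exact. At most two configurations of each size are stored at once, so the memory is $O(N)$.

Steps 2--4 have an expected cost $t_k=O(N_k)$ per trial, and the expected number of trials is $1/a_k$. Wald's identity gives $T_{k+1}=(2T_k+t_k)/a_k$, whose solution is
\begin{equation}
T_n=2^n\Big[\,T_0\prod_{k=0}^{n-1}\frac1{a_k}+\sum_{j=0}^{n-1}\frac{t_j}{2^{j+1}}\prod_{k=j}^{n-1}\frac1{a_k}\Big].
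\label{eq:T}
\end{equation}
The ratios $t_j/2^{j+1}$ are bounded. With $a_k\geq1/3$ the bracket is $O(3^n)$, so $T_n=O(6^n)$. This is Eq.~(\ref{eq:main}).

For the rest of the theorem, write Eq.~(\ref{eq:a}) as
\[
\frac{\ln Z(G_{k+1})}{N_{k+1}}=\frac{\ln Z(G_k)}{N_k}+\frac{\ln a_k}{N_{k+1}} .
\]
Summing from $k$ onward shows that the limit in Eq.~(\ref{eq:y}) exists and that
\begin{equation}
\ln y_k=\sum_{j\geq0}2^{-j-1}\ln\frac1{a_{k+j}} .
\end{equation}
Since $1/3\leq a_{k+j}\leq1$, we obtain $1\leq y_k\leq3$. Also $a_k=y_{k+1}/y_k^2$, so
\begin{equation}
\prod_{k<n}\frac1{a_k}=\frac{y_0}{y_n}\prod_{k<n}y_k .
\label{eq:prod}
\end{equation}
The bracket in Eq.~(\ref{eq:T}) lies between $T_0$ and $O(n)$ times this product. This gives Eq.~(\ref{eq:cost}) and completes the proof.

A Markov chain with dynamic exponent $z$ spends of order $NL^z$ operations per independent configuration, where $L\sim N^{1/2}$. We therefore define an effective exponent by $T_n=NL^{z+o(1)}$. If $y_k$ tends to a limit $y$, Eq.~(\ref{eq:cost}) gives
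\begin{equation}
z=2\log_2y .
\label{eq:z}
\end{equation}
The exponent is thus fixed by an equilibrium amplitude, and it never exceeds $2\log_23<3.17$. If the numbers $y_k-1$ are summable, the running time is $O(N\log N)$. If $y=2$, the value for two coexisting phases of equal weight, then $z=2$.

At an Ising critical point $y$ is slightly less than $2$. Consider first the square lattice with $J_{ij}=1$, $H_i=0$, $\sinh2\beta=1$ and $L_0=1$. After Fourier transformation, the Kac--Ward formula on a torus (Theorem 3.3 of Ref.~\cite{Cim}) reads
\begin{equation}
y_k=\frac12\sum_\theta P_k(\theta),\qquad
P_k(\theta)=\prod_{\kappa\in K_k(\theta)}\Big[\frac{4-2\cos\kappa_1-2\cos\kappa_2}{\bar\omega}\Big]^{1/2}.
\end{equation}
Here $\bar\omega$ is the geometric mean of the numerator over the Brillouin zone. The pair $\theta=(\theta_1,\theta_2)$ runs over $(+,-)$, $(-,+)$ and $(-,-)$; the fourth sector vanishes at criticality. The set $K_k(\theta)$ consists of the $N_k$ momenta with $e^{i\kappa\cdot\ell_k}=\theta_1$ and $e^{i\kappa\cdot R\ell_k}=\theta_2$. For the ordinary $L\times L$ torus, that is, for even $k$, Ferdinand and Fisher \cite{FeFi} found the limits of these products as ratios of theta functions. Their values are
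\begin{equation}
P_k(+,-)\to2^{1/4},\qquad P_k(-,-)\to2^{1/2}\qquad(k\text{ even}).
\label{eq:FF}
\end{equation}

The tilted tori need no new calculation. By rotation symmetry $P_k(+,-)=P_k(-,+)$; call this number $r_k$. Since $\ell_{k+1}=\ell_k+R\ell_k$ and $R\ell_{k+1}=R\ell_k-\ell_k$, the set $K_{k+1}(-,-)$ is the disjoint union of $K_k(+,-)$ and $K_k(-,+)$. Hence $P_{k+1}(-,-)=r_k^2$. The two limits in Eq.~(\ref{eq:FF}) then say that $r_k\to2^{1/4}$ through both even and odd $k$. Finally $y_k=r_k+r_{k-1}^2/2$, so
\begin{equation}
y=2^{1/4}+2^{-1/2}=1.8963\ldots,\qquad z=1.846\ldots
\label{eq:zc}
\end{equation}

The same exponent holds rigorously on a critical line with fields and without spin-flip symmetry. Decorate each bond of the square lattice with a middle spin, coupled to both ends with unit strength \cite{Fisher,Mermin}. Put a field $H'$ on the middle spins and a field $H$ on the original ones. This system is square-symmetric. Summing over one middle spin gives
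\[
2\cosh\beta(\sigma_i+\sigma_j+H')=A\,e^{K\sigma_i\sigma_j+h(\sigma_i+\sigma_j)},
\]
where $A$ is independent of the spins and
\[
e^{4K}=1+\frac{\sinh^22\beta}{\cosh^2\beta H'},\qquad
e^{4h}=\frac{\cosh\beta(H'+2)}{\cosh\beta(H'-2)} .
\]
Consider the line
\begin{equation}
\sinh^22\beta=(2+2\sqrt2)\cosh^2\beta H',\qquad \beta H=-4h .
\end{equation}
On it, the partition function of every torus is that of the critical zero-field model times a factor $A$ for each decorated bond. These factors cancel from $y_k$, so Eq.~(\ref{eq:zc}) applies.

For $H'\neq0$ the two fields have opposite signs and act on sites of different degree, so no lattice symmetry combined with a spin flip preserves the Hamiltonian. The decoration identity is used only to evaluate $y$; the algorithm itself runs on the decorated lattice and makes no use of it. For comparison, single-spin-flip dynamics of the critical Ising model has $z\geq2$ rigorously \cite{MSW}, and $z\approx2.17$ numerically \cite{NiBl}.

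The torus amplitude $y$ is believed to be universal \cite{PrFi}. If it is, Eq.~(\ref{eq:zc}) holds at every square-symmetric critical point in the Ising class, including those of the staggered field model. We have not proved this, and on that critical line our unconditional result is Eq.~(\ref{eq:main}). Nor do we match the small exponent measured there for the RMC algorithm with spin flips. The gain is that the samples are exact and independent, the running time is proved, and the flip symmetry is not required. Where the RMC algorithm is fast, one call to the present algorithm supplies it with an exactly equilibrated initial replica.

The theorem extends to hard squares at every activity. In the staggered field model, let $n_i=1$ where the spin opposes its field and $n_i=0$ elsewhere. The weight becomes proportional to
\[
\lambda^{\sum_in_i}\,e^{-4\beta\sum_{\langle i,j\rangle}n_in_j},\qquad \lambda=e^{2\beta(4-H)} .
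\]
Letting $\beta\to\infty$ at fixed $\lambda$ gives the hard-square gas. On each torus the Gibbs distribution converges and $p_{ij}\to1$. Equations (\ref{eq:lift}), (\ref{eq:a}) and (\ref{eq:third}) therefore hold in the limit, and the rest of the proof is unchanged.

Planarity and the fourfold axis enter the theorem only through Eq.~(\ref{eq:third}). The lifting step and Eqs.~(\ref{eq:T}) and (\ref{eq:prod}) are valid for any sequence of double covers of a ferromagnet, with arbitrary fields on the base graph. In any dimension, a bound $y_k\leq\bar y$ on the finite-size correction thus yields an exact sampler with expected cost $O(N^{1+\log_2\bar y}\log N)$. Proving such a bound in three dimensions, or in the plane without the fourfold axis, remains open. The construction also needs sizes of the form $2^mL_0$ and periodic fields, so it does not address the random field Ising model.

\end{document}
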